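\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\IN}{{\mathbb N}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Semi-quasianalytic sets}
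\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a quasianalytic class, Weierstrass preparation may fail and the local rings
need not be Noetherian. We prove that the basic structure theorems for
semianalytic sets hold nevertheless, even within any subalgebra closed under
differentiation. Connected components, closures and Whitney strata of a
relatively compact set defined by inequalities can be defined by inequalities
from the same algebra. So can the locus where any first-order property of germs
holds. Unrestricted exponentials can be adjoined; in particular, the connected
components of a quantifier-free definable set in the real exponential field are
quantifier-free definable. We also prove the Br\"ocker--Scheiderer theorem for
quasianalytic inequalities.
\end{abstract}

\maketitle

\section{Introduction}
\emph{Semianalytic} sets are sets given locally by finitely many analytic
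equations and inequalities. {\L}ojasiewicz proved that their closures and
connected components are semianalytic, and that they have semianalytic Whitney
stratifications (\cite{Lo}; see also \cite[\S2]{BM1}). On a compact analytic
manifold, components can be described by global functions \cite{Ru}, and the
Br\"ocker--Scheiderer theorem holds: in dimension $d$, every finite system of
strict inequalities is equivalent to a system of $d$ of them \cite{ABR}. The
proofs rest on the Weierstrass preparation theorem, or on the theory of excellent
Noetherian rings.

Neither tool is available in a general \emph{quasianalytic class}. Preparation
fails \cite{ABBNZ}, \cite{PR}. Noetherianity, which was doubted in \cite{BM2} and
\cite{BMV}, has recently been disproved by Belotto da Silva and Kiro \cite{BK}.
Resolution of singularities does hold \cite{BM2}, and leads to an $o$-minimal
structure \cite{RSW}. These results describe components and strata as
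\emph{images} of sets defined by inequalities. That is a weaker conclusion: such
an image need not be defined by quasianalytic inequalities even when it is a curve
\cite{N}. We show here that images are not needed, and that the new inequalities
can be taken to be polynomial in the coordinates and in the derivatives of the
given functions.

Fix a quasianalytic class $\cQ$ (see Section \ref{sec:quasian}).

\begin{definition}
Let $U\subset\IR^n$ be open, and let $\cA\subset\cQ(U)$ be a subalgebra which
contains the polynomials and is stable under partial differentiation. Given
$m\geq0$, consider the algebra
$$
\cB:=\cA[t_1,\dots,t_m,e^{\pm t_1},\dots,e^{\pm t_m}]
$$
of functions on $U\times\IR^m$. (If $m>0$, we assume that $\exp\in\cQ(\IR)$. We
allow $n=0$.) A \emph{$\cB$-set} is a finite union of sets
$\{g=0,\,f_1>0,\dots,f_l>0\}$, where $g,f_i\in\cB$. It is \emph{$U$-bounded} if its
projection to $U$ is relatively compact in $U$.
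\end{definition}

No bound is imposed on $t$, and no finiteness assumption is made on $\cA$. The case
$m=0$, $\cA=\cQ(U)$ is that of \emph{semi-quasianalytic} sets.

\begin{theorem}\label{thm:main}
Let $X$ be a $U$-bounded $\cB$-set. Then:
\begin{enumerate}
\item each of the finitely many connected components of $X$ is a $\cB$-set;
\item $\overline X$ is a finite union of sets $\{f_1\geq0,\dots,f_l\geq0\}$, where
$f_i\in\cB$;
\item $\overline X$ has a finite Whitney stratification, compatible with any given
finite family of $\cB$-sets, whose strata are $\cB$-sets and connected
$\cQ$-submanifolds.
\end{enumerate}
\end{theorem}

Projections of $\cB$-sets need not be $\cB$-sets. Quantifiers can be eliminated,
however, when they range over an arbitrarily small neighbourhood of a variable
point. Given $f_1,\dots,f_p\in\cB$, $y\in U\times\IR^m$ and small $\ep>0$, let
$\IR_{y,\ep}$ denote the ordered field $\IR$, with all real constants, a symbol for
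$\ep$, and the functions $v\mapsto f_i(y+v)$, $|v|\leq\ep$ (extended by zero).

\begin{theorem}\label{thm:local}
Let $X$ be a $U$-bounded $\cB$-set and let $\varphi$ be a first-order sentence.
Then the set of $y\in X$ such that $\varphi$ holds in $\IR_{y,\ep}$ for all
sufficiently small $\ep$ is a $\cB$-set.
\end{theorem}

Thus a first-order property of the germs of the $f_i$ at $y$ is decided by finitely
many polynomial inequalities in $y$ and their Taylor coefficients.

\begin{theorem}\label{thm:BS}
Suppose that $X=\{h_1\geq0,\dots,h_p\geq0\}\subset U$ is compact and of dimension
$d\geq1$, where $h_i\in\cA$. For any $f_1,\dots,f_l\in\cA$, there are
$g_1,\dots,g_d\in\cA$ such that
$$
X\cap\{f_1>0,\dots,f_l>0\}=X\cap\{g_1>0,\dots,g_d>0\}.
$$
\end{theorem}

Since $\cA$ is arbitrary, the theorems have consequences that seem to be new even
for analytic functions.

\begin{corollary}\label{cor}\leavevmode
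\begin{enumerate}
\item If $X\subset\IR^k$ is quantifier-free definable (with parameters) in
$(\IR,+,\cdot,<,\exp)$, then so is every connected component of $X$.
\item The connected components of a restricted semi-Pfaffian (or semi-Noetherian)
set are semi-Pfaffian (or semi-Noetherian), for the same chain.
\item Let $V$ be connected and open, let $0\neq G\in\cQ(V\times\IR)$, and let
$f:V\to\IR$ be a continuous solution of $G(x,f(x))=0$. Over any compact box in $V$,
the graph of $f$ is defined by sign conditions on finitely many polynomials in the
coordinates and the derivatives of $G$.
\end{enumerate}
\end{corollary}

Part (3) applies to the arc-quasianalytic functions of Bierstone, Milman and
Valette, by \cite[Lemma 4.1]{BMV}.

The closest earlier results are due to Gabrielov, who showed that closures can be
described using derivatives alone, for analytic functions on a compact box
\cite{G1} and for Pfaffian functions \cite{G2}. Gabrielov and Vorobjov \cite{GV}
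partition a semi-Pfaffian set into semi-Pfaffian manifolds, which need not be
connected or satisfy Whitney's conditions. Components have been described as
projections; see the discussion in \cite{BV}. Quantifier elimination fails in the
exponential field, even with division \cite{G3}. Our proofs give no complexity
bounds, and do not cover general Pfaffian functions up to the boundary of their
domain.

To prove Theorem \ref{thm:main}(1), we show that two nonstandard points at which
all functions of $\cB$ have the same signs lie in the same component. We descend
through the convex valuations of the field generated by the values of these
functions. At each step, Taylor expansion at a simpler point gives a problem that
is semialgebraic in the displacement. The point of view is that of the real
spectrum of Coste and Roy (see \cite{ABR}). The valuation theory is that of
\cite{DL}, \cite{D}, and its use to control exponentials goes back to Wilkie
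\cite{W}.

\section{Quasianalytic classes}\label{sec:quasian}

As in \cite{BM2}, \cite{BMV}, a \emph{quasianalytic class} $\cQ$ consists of
algebras $\cQ(U)\subset\cC^\infty(U)$, for all open $U\subset\IR^n$ and all $n$,
which contain the polynomials, are closed under composition, and have the following
properties.
\begin{enumerate}
\item If $f\in\cQ(U)$ vanishes on $\{x_i=c\}$, then $f/(x_i-c)\in\cQ(U)$.
\item A $\cQ$-mapping with invertible differential at a point has a local inverse of
class $\cQ$.
\item A function of class $\cQ$ which is flat at a point vanishes near that point.
\end{enumerate}

Let $\IR_\cQ$ be the real field expanded by the restrictions of functions of class
$\cQ$ to compact boxes, and let $T$ be its theory. Then $\IR_\cQ$ is $o$-minimal and
polynomially bounded, with field of exponents $\IQ$ \cite[\S5]{RSW}. Its expansion
by $\exp$ is $o$-minimal \cite{S}. \emph{Definable} will refer to this expansion,
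and \emph{$T$-definable} to $\IR_\cQ$. A $U$-bounded $\cB$-set is definable, so it
has finitely many components, each definable. We will use the following facts.

\begin{enumerate}
\item[(Q1)] For a $T$-definable family of $\cC^\infty$ functions, there is $k$ such
that a member of the family which vanishes to order $k$ at a point vanishes near
that point \cite{Mi}.
\item[(Q2)] If $f,g$ are continuous $T$-definable functions on a compact set, and $f$
vanishes on $\{g=0\}$, then $|f|^L\leq C|g|$, for some $L,C$ \cite{DM}.
\item[(Q3)] A decreasing sequence of zero sets of functions in $\cQ(U)$ stabilizes on
every compact subset of $U$ \cite[\S6]{BM2}.
\end{enumerate}

Put $N:=n+m$ and $y=(x,t)$. For a subgroup $\La\subset\IZ^m$, let
$\cB_\La:=\cA[t][e^{\la t}:\la\in\La]$, where $\la t$ is the scalar product. Every
$f\in\cB$ is a finite sum $\sum p_\la e^{\la t}$, where $0\neq p_\la\in\cA[t]$. If $d$
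is the largest degree in $t$ of the $p_\la$, we call
$$
\mu_f:=(1+|t|^2)^d\sum e^{\la t}
$$
the \emph{majorant} of $f$. If $f\in\cB_\La$, then $\mu_f\in\cB_\La$. For every compact
ball $B'\subset U$, there are real constants $C_\beta$ such that
\begin{equation}\label{eq:maj}
|\partial^\beta f(y')|\leq C_\beta\,\mu_f(y),\qquad y,y'\in B'\times\IR^m,\quad
|y-y'|\leq1.
\end{equation}

\begin{remark}\label{rem:family}
For $y\in B'\times\IR^m$ and a small fixed $r>0$, the function $v\mapsto f(y+v)$,
$|v|\leq r$, is $T$-definable uniformly in the parameters $y,e^{t_1},\dots,e^{t_m}$.
This follows from the addition formula for $\exp$.
\end{remark}

\section{Convex valuations}\label{sec:val}

Fix $\kappa>2^{\aleph_0}$ and an elementary extension $R$ of $(\IR_\cQ,\exp)$ which is
$\kappa$-saturated, and strongly $\kappa$-homogeneous as an ordered field. Write
$X^*$ for the extension to $R$ of a definable set $X$. Two elements of $X^*$ are
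\emph{joined in $X$} if both lie in $C^*$, for some component $C$ of $X$. This is an
equivalence relation. It is preserved by continuous definable mappings, and holds
for the ends of a path in $X^*$ definable in $R$.

From now on, a \emph{point} $a$ means $a=(x,t)\in R^N$, where $x$ is infinitely close
to some $x_0\in U$. The letter $B$ will denote a real open ball with centre $x_0$ and
closure in $U$. The values $f(a)$, $f\in\cB$, form a subring $\cB(a)$ of $R$. We write
$a\equiv b$ if every $f\in\cB$ has the same sign ($+$, $0$ or $-$) at $a$ and $b$. In
this case, $f(a)\mapsto f(b)$ extends to an isomorphism of ordered fields
$\Frac\cB(a)\to\Frac\cB(b)$.

\begin{lemma}\label{lem:crit}
Let $Y$ be a definable subset of a $U$-bounded $\cB$-set $X$. If $Y^*$ is a union of
$\equiv$-classes, then $Y$ is a $\cB$-set.
\end{lemma}

\begin{proof}
By saturation, there is a finite subset of $\cB$ on which no $a\in Y^*$ and
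$b\in X^*\setminus Y^*$ have the same signs. These signs determine $Y$ within $X$.
\end{proof}

Let $O$ be a convex subring of $R$. It is a valuation ring containing $\IR$, and its
maximal ideal $\fm$ consists of infinitesimals. A \emph{coefficient field} of $O$ is an
elementary $T$-substructure $M\subset O$ of $R$ such that $O=M+\fm$. Each $z\in O$ then
has a unique \emph{representative} $\bar z\in M$ modulo $\fm$. Let $M\langle z\rangle$
denote the $T$-definable closure of $M$ and $z$.

\begin{enumerate}
\item[(V1)] Every elementary $T$-substructure contained in $O$ extends to a coefficient
field of $O$ \cite[\S\S2,\,4]{DL}.
\item[(V2)] (Wilkie inequality.) If $M\subset O$ is an elementary $T$-substructure and
$z\in R^r$, then the value group of $M\langle z\rangle$ has $\IQ$-dimension at most $r$
\cite[\S5]{D}.
\end{enumerate}

\begin{lemma}\label{lem:exp}
Assume that $\exp\in\cQ(\IR)$. Let $z\in R^r$, where $e^{\pm z_i}\in O$ for all $i$. Then
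$O$ has a coefficient field $M$ such that $e^{\bar z_i}\in M$ for all $i$.
\end{lemma}

\begin{proof}
We use induction on $r$. If $z$ is finite (i.e., bounded by a real number), any $M$
will do. Otherwise, the $\gamma\in\IZ^r$ such that $\gamma z/|z|$ is infinitesimal
form a proper direct summand. After a unimodular change, $z=(z',z'')$, where $z'$
corresponds to this summand. Let $O'\subset O$ be the convex hull of
$\IR[z,e^{\pm z'}]$. By induction, $O'$ has a coefficient field $M'$ containing the
$e^{\tilde z'_i}$, where $\tilde z$ is the representative of $z$ in $M'$.

Put $w_i:=e^{\tilde z''_i}$; these are units of $O$. Since $e^{\ep|z|}\notin O'$ for
every real $\ep>0$, the values of the $w_i$ with respect to $O'$ are linearly
independent over $\IQ$. By (V2), they span the value group of $M'\langle w\rangle$.
Every nonzero element of $M'\langle w\rangle$ is therefore a unit of $O'$ times a
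product of rational powers of the $w_i$. Hence $M'\langle w\rangle\subset O$, and it
extends to a coefficient field $M$ of $O$. Finally, $\bar z_i-\tilde z_i\in M$ is
infinitesimal, so that $e^{\bar z_i}=e^{\tilde z_i}e^{\bar z_i-\tilde z_i}\in M$.
\end{proof}

Let $a=(x,t)$ be a point with coordinates in $O$. Set
$$
\La(O):=\{\la\in\IZ^m: e^{\pm\la t}\in O\},\qquad \cB_O:=\cB_{\La(O)}.
$$
Then $\La(O)$ is a direct summand of $\IZ^m$, and $\cB_O(a)\subset O$. We say that $a$ is
\emph{$O$-reduced} if every nonzero element of $\cB_O(a)$ is a unit of $O$.

\begin{lemma}\label{lem:foot}
There is a coefficient field $M$ of $O$ such that, for all $f\in\cB_O$, the
representative of $f(a)$ is $f(\bar a)$.
\end{lemma}

\begin{proof}
If $m>0$, apply Lemma \ref{lem:exp} to the $\la t$, for $\la$ in a basis of $\La(O)$; if
$m=0$, take any $M$. Then $f(\bar a)\in M$, and $f(a)-f(\bar a)\in\fm$ by
\eqref{eq:maj}.
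\end{proof}

\begin{remark}\label{rem:dom}
Suppose that $a$ is $O$-reduced. Write $f\in\cB$ as $\sum f_\la e^{\la t}$, where
$f_\la\in\cB_O$ and $\la$ runs over a complement of $\La(O)$. The nonzero terms at $a$
have distinct valuations. Thus $f(a)=0$ only if all $f_\la(a)=0$. Otherwise, let $\la_*$
maximize $\la t$ among the indices with $f_\la(a)\neq0$, and put
$$
f^\circ:=\sum_{f_\la(a)\neq0}f_\la\, e^{(\la-\la_*)t}.
$$
Then $f^\circ(a)\in f_{\la_*}(a)(1+\fm)$, so that $f(a)$ has the sign of $f_{\la_*}(a)$.
Moreover, $\mu_{f^\circ}(a)$ is bounded by an element of $\cB_O(a)$.
\end{remark}

\section{Preliminary lemmas}\label{sec:prelim}

Set $q:=N+2$. The first lemma is a standard form of the inverse function theorem.
It holds over $R$, by transfer, for the mappings that we consider.

\begin{lemma}\label{lem:ift}
Let $\ep>0$ be smaller than a constant depending on $N$. Let $G$ be a $\cC^2$ mapping
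to $\IR^N$ from the ball of radius $\ep$ about $y\in\IR^N$. Assume that its first and
second partial derivatives are bounded by $1/\ep$, and that $|\det G'(y)|\geq\ep$. Then
$|G(y')-G(y'')|\geq\ep^q|y'-y''|$ on the closed ball of radius $\ep^q$ about $y$, and
the image of this ball contains the ball of radius $\ep^{2q}$ about $G(y)$.
\end{lemma}

\begin{proof}
By Cramer's rule, $\|G'(y)^{-1}\|\leq C\ep^{-N}$. On the ball of radius $\ep^q$,
therefore, $G'(y)^{-1}G'$ is within $1/2$ of the identity. Apply the contraction
principle.
\end{proof}

The choice of equations of maximal rank in the next lemma is a familiar device;
cf.\ \cite{GV}, \cite{W}.

\begin{lemma}\label{lem:chart}
Let $a$ be a point, let $\La\subset\IZ^m$, and let $I:=\{f\in\cB_\La:f(a)=0\}$. There are
$u=(u_1,\dots,u_c)$ in $I$ and a list $s$ of $N-c$ coordinate functions, which can be
chosen in terms of $I$ alone, with the following properties.
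\begin{enumerate}
\item The Jacobian determinant $\Delta$ of $(s,u)$ does not belong to $I$.
\item The coordinate vector fields $\partial_s,\partial_u$ of $(s,u)$ preserve
$\cB_\La[1/\Delta]$, and the $\partial_s$ preserve $I\cdot\cB_\La[1/\Delta]$.
\item Every $f\in I$ vanishes on the component $W$ of
$\{u=0,\,\Delta\neq0,\,x\in B\}$ such that $a\in W^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $u_1,\dots,u_c\in I$ having a $c\times c$ Jacobian minor outside $I$, with $c$
maximal. Let $s$ be the complementary coordinates. If $f\in I$, then $df(a)$ is a
combination of the $du_i(a)$, so that $\partial_sf(a)=0$. This gives (1) and (2).

By (2), all derivatives $\partial_s^\beta f$ vanish at $a$. By transfer, for every $k$,
there is a real point of $W$ at which $f|_W$ vanishes to order $k$. By Remark
\ref{rem:family}, the germs of $f|_W$, in the coordinates $s$, belong to a single
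$T$-definable family. One of them is zero, by (Q1). Since $W$ is a connected
$\cQ$-manifold, $f|_W=0$.
\end{proof}

\begin{definition}
A point $a$ is \emph{good} if, for every $b\equiv a$ and every $U$-bounded $\cB$-set $X$
with $a\in X^*$, the points $a$ and $b$ are joined in $X$.
\end{definition}

\begin{lemma}\label{lem:poly}
Let $z=(z_1,\dots,z_p)$ be new variables, and let $Z$ be a $U$-bounded $\cB[z]$-set. There
is a finite set $H\subset\cB[z]$ with the following property. Suppose that $a$ is good,
$b\equiv a$, $(a,z)\in Z^*$, and each $h\in H$ has the same sign at $(a,z)$ and $(b,z')$.
Then $(a,z)$ and $(b,z')$ are joined in $Z$.
\end{lemma}

\begin{proof}
Write $Z=\{(y,z):(c(y),z)\in S\}$, where $c\in\cB^k$ and $S\subset\IR^k\times\IR^p$ is
semialgebraic. Take a cylindrical algebraic decomposition compatible with $S$, and
finitely many polynomials whose signs determine its cells. Let $H$ be obtained by
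substituting $c$ in these polynomials. Then $(c(a),z)$ and $(c(b),z')$ lie in the
extension of a single cell $\Sigma\subset S$. Let $\Sigma'\subset\IR^k$ be its projection.
The $\cB$-set $c^{-1}(\Sigma')$ lies in the projection of $Z$, so is $U$-bounded. It
therefore has a component $C$ with $a,b\in C^*$. The subset
$\{y\in C,\,(c(y),z)\in\Sigma\}$ of $Z$ is homeomorphic to the product of $C$ and an open
cube, and its extension contains both points.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}\,(1)]
By Lemma \ref{lem:crit}, we have to show that every point $a=(x,t)$ is good. We argue by
induction on $m$.

If $t$ is finite (in particular, if $m=0$), let $\La_0:=\IZ^m$. Otherwise, let $\La_0$ be
the proper direct summand of those $\la$ for which $\la t/|t|$ is infinitesimal. Put
$$
\rho:=2+|t|^2+\sum\left(e^{\la t}+e^{-\la t}\right),
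$$
summed over a basis of $\La_0$. Let $O_0$ be the ring of elements bounded by a power of
$\rho(a)$. Then $\La(O_0)=\La_0$. An infinitesimal displacement of $a$ changes neither
$\La_0$, $O_0$, nor the groups $\La(O)$.

For a convex ring $O\supset O_0$, let $\nu(a,O)$ be the number of convex subrings of
$\Frac\cB_O(a)$. This field lies in $\IR\langle a,e^{t_1},\dots,e^{t_m}\rangle$, so
$\nu(a,O)$ is finite, by (V2). We will prove two claims.

\begin{claim}\label{claim:base}
If $a$ is $O_0$-reduced, then $a$ is good.
\end{claim}

\begin{claim}\label{claim:step}
Suppose that $a$ is $O$-reduced, where $O\supset O_0$, and that
$K:=\Frac\cB_O(a)$ is not contained in $O_0$. Then there are a convex ring
$O_1\supset O_0$ and an $O_1$-reduced point $\hat a$, infinitely close to $a$, such that
$\nu(\hat a,O_1)<\nu(a,O)$, and such that $a$ is good if $\hat a$ is good.
\end{claim}

The claims imply the assertion. Indeed, every point is $R$-reduced. Starting with $O=R$,
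we can apply Claim \ref{claim:step} only finitely many times. When we stop,
$K\subset O_0$, so that the point reached is $O_0$-reduced.

\begin{proof}[Proof of Claim \ref{claim:base}]
If $t$ is finite, each coordinate of $a$ differs from a real number by an element of
the maximal ideal of $O_0$, which must be zero. Then $a$ is real, and $b\equiv a$ implies
$b=a$.

Suppose that $t$ is infinite. After a unimodular change of $t$, $\cB_{\La_0}$ is a
polynomial ring over an algebra with fewer than $m$ exponentials. By induction and
Lemma \ref{lem:poly}, every point is good with respect to $\cB_{\La_0}$. It is therefore
enough to find, for each $f\in\cB$, a $U$-bounded $\cB_{\La_0}$-set $Y$ on which $f$ has
constant sign, with $a\in Y^*$.

Write $f=\sum f_\la e^{\la t}$ as in Remark \ref{rem:dom}. We require that $x\in B$ and
that each $f_\la$ have the same sign as at $a$. This suffices if $f(a)=0$. Otherwise, for
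the indices with $f_\la(a)\neq0$, we also require
$$
\rho^{-k}\leq|f_\la|\leq\rho^k,\qquad (\la_*-\la)t\geq\ep|t|\quad(\la\neq\la_*),
$$
where $k\in\IN$ and the real number $\ep>0$ are chosen so that $a$ satisfies these
conditions. Finally, we require $|t|\geq1/\ep'$, and $|\la t|\leq\ep'|t|$ for $\la$ in the
basis of $\La_0$. These conditions hold at $a$ for every real $\ep'>0$. For small $\ep'$,
they make $\rho^{2k}e^{-\ep|t|}$ as small as we like, so that $f$ has the sign of
$f_{\la_*}$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:step}]
We divide the argument into four steps.

\medskip\noindent
\emph{Step 1. The point $\hat a$.}
The field $K$ has a largest proper convex subring, so there is a positive $\eta\in K$
whose negative powers are cofinal in $K$. Set
$$
O_1:=\{r\in R:|r|^k\leq1/\eta\text{ for all }k\in\IN\}.
$$
Its maximal ideal is $\fm_1=\{r:|r|^k\leq\eta\text{ for some }k\geq1\}$. We have
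$O_0\subset O_1\subset O$, because $1/\eta\in O\setminus O_0$. Replacing $\eta$ by a power
does not change $O_1$. Put
$$
\cB_1:=\cB_{O_1},\qquad P:=\{f\in\cB_1:f(a)\in\fm_1\}.
$$

By Lemma \ref{lem:foot}, $P$ is the ideal in $\cB_1$ of a point $\bar a\in a+\fm_1^N$. Let
$(s,u)$ and $\Delta$ be given by Lemma \ref{lem:chart} for $P$. On $a+\fm_1^N$, the values
of $\Delta$ are units of $O_1$. Apply Lemma \ref{lem:ift} at $\bar a$, with $\ep$ a
sufficiently small unit of $O_1$. It shows that $(s,u)$ maps $a+\fm_1^N$ bijectively onto
$(s(\bar a),0)+\fm_1^N$, with an inverse that is definable and smooth on a larger ball.
Define $\hat a\in a+\fm_1^N$ by
$$
s(\hat a)=s(a),\qquad u(\hat a)=0.
$$
A definable path in $\{u=0,\,\Delta\neq0\}$ joins $\bar a$ to $\hat a$, so $P$ vanishes at
$\hat a$, by Lemma \ref{lem:chart}(3). If $f\in\cB_1\setminus P$, then $f(\hat a)$ is a unit
with the sign of $f(a)$. Thus $\hat a$ is $O_1$-reduced. The ordered field
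$\Frac\cB_1(\hat a)$ embeds in the residue field of the proper convex subring $O_1\cap K$ of
$K$. Hence $\nu(\hat a,O_1)<\nu(a,O)$.

Assume from now on that $\hat a$ is good, and let $b\equiv a$. Let $\eta'$ correspond to
$\eta$ under the isomorphism $\Frac\cB(a)\to\Frac\cB(b)$, and define $O_1'$ using $\eta'$.
The group $\La(O_1)$ and the ideal $P$ are the same for $b$, $O_1'$ as for $a$, $O_1$. We can
therefore construct $\hat b$ in the same way, with the same $(s,u)$. The functions of
$\cB_1$ have the same signs at $\hat a$ and $\hat b$. So do all functions of $\cB$, by Remark
\ref{rem:dom}; i.e., $\hat a\equiv\hat b$.

\medskip\noindent
\emph{Step 2. Comparison of $(a,\hat a)$ and $(b,\hat b)$.}
Call $(r,r')\in O_1\times O_1'$ \emph{matched} if, for every $k$, there is a quotient $F$ of
elements of $\cB$, with denominator nonzero at $a$, such that
$$
|r-F(a)|\leq\eta^k,\qquad|r'-F(b)|\leq\eta'^{\,k}.
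$$
Matched pairs form an $\IR$-algebra, which contains $(\eta,\eta')$ and the pairs of
coordinates $(a_i,b_i)$. Approximating to order $k+1$ and using $a\equiv b$, we see that
\begin{equation}\label{eq:sign}
\text{if $(r,r')$ is matched and $|r|\geq\eta^k$ for some $k$, then $rr'>0$.}
\end{equation}

If $f\in\cB$ and $\mu_f(a)\in O_1$, then $(f(\hat a),f(\hat b))$ is matched. To see this, put
\begin{equation}\label{eq:Fj}
F_j:=\sum_{|\beta|<j}\frac{(-u)^\beta}{\beta!}\,\partial_u^\beta f\ \in\ \cB[1/\Delta].
\end{equation}
Each $\partial_u^\beta f$ is a combination of partial derivatives of $f$ with coefficients
in $\cB_1[1/\Delta]$. By \eqref{eq:maj}, its values on $a+\fm_1^N$ lie in $O_1$. Taylor's
formula on the segment from $(s(a),u(a))$ to $(s(a),0)$ gives
$f(\hat a)-F_j(a)\in|u(a)|^jO_1$. Since $|u(a)|\in\fm_1$, this is smaller than $\eta^k$ for
large $j$. The same argument applies at $b$.

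\medskip\noindent
\emph{Step 3. Reduction to a set with semialgebraic fibres.}
Let $X$ be a $U$-bounded $\cB$-set with $a\in X^*$. Apply Lemma \ref{lem:chart} to the ideal
of $a$ in $\cB_O$. Denote the resulting coordinates by $(s',g)$, their Jacobian determinant
by $\delta$, and the manifold by $W$. Consider the functions $f$ which define $X$. By Remark
\ref{rem:dom}, those which vanish at $a$ vanish on $W$, and each of the others has the same
sign as $f^\circ$ on $W$. Let $f_1,\dots,f_l$ consist of these $f^\circ$, of $\delta$, and of a
quadratic polynomial defining $B$, with signs chosen so that all $f_i(a)>0$. Put
$$
X':=\{g=0,\,f_1>0,\dots,f_l>0\}.
$$
The component of $X'$ whose extension contains $a$ lies in $W$, hence in $X$. It is
therefore enough to show that $a$ and $b$ are joined in $X'$.

Let $\mu$ be the sum of the majorants of the $f_i$ and of the components of $g$. By Remark
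\ref{rem:dom}, after replacing $\eta$ by a power, we have
\begin{equation}\label{eq:eta}
\mu(a)^3\leq1/\eta,\qquad f_i(a)\geq4\eta,
\end{equation}
and hence the same inequalities for $b$, $\eta'$. Choose an even $j\geq2$ such that
$|a-\hat a|^j\leq\eta^2$ and $|b-\hat b|^j\leq\eta'^{\,2}$. Let $Jf(y,v)\in\cB[v]$ denote the
Taylor polynomial of $f$ at $y$ of degree $j(2q+3)-1$. For a small real $\ep_0>0$, let $Z$ be
the set of $(y,v,\ep)$ such that
\begin{gather*}
x\in B,\qquad0<\ep<\ep_0,\qquad\ep\,\mu(y)^2<1,\qquad|v|^j<\ep,\\
|Jg(y,v)|<\ep^{2q+2},\qquad Jf_i(y,v)>2\ep\quad(i=1,\dots,l).
\end{gather*}
Then $Z$ is a $U$-bounded $\cB[v,\ep]$-set.

The conditions in the first line and \eqref{eq:maj} imply that the derivatives of $g$ and the
$f_i$ of order at most $j(2q+3)$ are bounded by $C\ep^{-1/2}$ within a fixed distance of $y$.
In particular,
\begin{equation}\label{eq:rem}
|f(y+v)-Jf(y,v)|\leq C\ep^{2q+5/2},\qquad f=g,f_1,\dots,f_l.
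\end{equation}
If $\ep_0$ is small enough, then $|g(y+v)|<\ep^{2q}$ and $f_i(y+v)>\ep$ on $Z$; in particular,
$|\delta(y+v)|>\ep$. By Lemma \ref{lem:ift}, there is a unique $\pi=\pi(y,v,\ep)$ such that
$$
|\pi-(y+v)|\leq\ep^q,\qquad s'(\pi)=s'(y+v),\qquad g(\pi)=0.
$$
Moreover, $f_i(\pi)>\ep-C\ep^{q-1/2}>0$. We get a definable mapping $\pi:Z\to X'$, which is
continuous by uniqueness.

Write $z=(v,\ep)$, $z_a:=(a-\hat a,\eta)$, $z_b:=(b-\hat b,\eta')$ and $k:=2q+4$. Then
\begin{equation}\label{eq:margin}
(\hat a,z)\in Z^*\ \text{ if }|z-z_a|\leq\eta^k,\qquad
(\hat b,z)\in Z^*\ \text{ if }|z-z_b|\leq\eta'^{\,k}.
\end{equation}
Indeed, for such $z$, the ratios $\ep/\eta$ and $\mu(\hat a)/\mu(a)$ are infinitely close to
$1$. The first line of conditions then follows from \eqref{eq:eta} and the choice of $j$. The
values of $g$ and $f_i$ at $\hat a+v$ differ from those at $a$ by at most $\eta^{2q+3}$, so the
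second line follows from \eqref{eq:eta} and \eqref{eq:rem}. The argument for $b$ is the same.

Since $g(a)=g(b)=0$, we have $\pi(\hat a,z_a)=a$ and $\pi(\hat b,z_b)=b$. It remains to show
that $(\hat a,z_a)$ and $(\hat b,z_b)$ are joined in $Z$.

\medskip\noindent
\emph{Step 4. Perturbation.}
Let $H$ be given by Lemma \ref{lem:poly} for $Z$. A value $h(\hat a,z_a)$ may be too small for
\eqref{eq:sign} to apply, so we move $z_a$ and $z_b$. We will find $\theta\in\IR^{N+1}$,
$|\theta|\leq1$, such that every $h\in H$ has the same sign at
\begin{equation}\label{eq:pert}
(\hat a,\,z_a+\eta^k\theta)\qquad\text{and}\qquad(\hat b,\,z_b+\eta'^{\,k}\theta).
\end{equation}

Write $h=\sum h_\la e^{\la t}$, where $h_\la\in\cB_1[z]$ and $\la$ runs over a complement of
$\La(O_1)$. Delete each $h_\la$ all of whose coefficients lie in $P$; this changes no value over
$\hat a$ or $\hat b$. If nothing is left, $h$ vanishes at both points. Otherwise, divide $h$ by
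the remaining exponential which is largest at $\hat a$. Now every coefficient of $h$ has a
majorant with value in $O_1$ at $a$, and some coefficient is a unit of $O_1$ at $\hat a$. By
Step 2, the values of $h$ at the points \eqref{eq:pert} are matched, for every real $\theta$.

The polynomial $\theta\mapsto h(\hat a,z_a+\eta^k\theta)$ has a coefficient of absolute value
at least $\eta^{k\deg h+1}$. Otherwise, substituting $\theta=(z-z_a)/\eta^k$ would put all
coefficients of $h(\hat a,z)$ in $\fm_1$. Divide this polynomial by a coefficient of largest
absolute value and take standard parts, to get a nonzero real polynomial. Choose $\theta$
outside the zero sets of these finitely many real polynomials. Then
$|h(\hat a,z_a+\eta^k\theta)|\geq\eta^{k\deg h+2}$, and the two signs agree, by
\eqref{eq:sign}.

Since $\hat a$ is good and $\hat a\equiv\hat b$, the points \eqref{eq:pert} are joined in $Z$,
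by Lemma \ref{lem:poly}. By \eqref{eq:margin}, line segments in $Z^*$ join them to
$(\hat a,z_a)$ and $(\hat b,z_b)$.
\end{proof}

Both claims are proved, and (1) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The set $Y$ in question is definable. Let $a\equiv b$ in $X^*$. By Lemma \ref{lem:crit}, we have
to show that $a\in Y^*$ if and only if $b\in Y^*$. By homogeneity, $f(a)\mapsto f(b)$ extends to
an automorphism $\tau$ of the ordered field $R$, which fixes $\IR$.

Regard $R$ as a model of $T$, and adjoin $\ep>0$ smaller than all positive elements of $R$. The
convex hull of $R$ in $R\langle\ep\rangle$ is a valuation ring with residue field $R$ and value
group $\IQ$. Since $T$ is polynomially bounded, $R\langle\ep\rangle$ has an elementary extension
$L$ which, as a valued field, is an immediate and spherically complete extension \cite{Ka}. Thus
$L$ is a maximal immediate extension of $R(\ep^\IQ)$. Such extensions are unique in residue
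characteristic zero \cite{Ky}. Hence $\tau$ extends to a field automorphism of $L$ fixing $\ep$.
It preserves the order, since $L$ is real closed.

By Remark \ref{rem:family}, $f_i(a+v)$ and $f_i(b+v)$ make sense for $v\in L^N$, $|v|\leq\ep$.
They differ from their Taylor polynomials of degree $k$ by at most $\ep^k$. Since
$\tau(\partial^\beta f_i(a))=\partial^\beta f_i(b)$ for all $\beta$, we get
$$
|\tau(f_i(a+v))-f_i(b+\tau v)|\leq2\ep^k,\qquad k\in\IN.
$$
The value group is $\IQ$, so the left-hand side is zero. Thus $\tau$ is an isomorphism between
the structures $L_{a,\ep}$ and $L_{b,\ep}$, defined like $\IR_{y,\ep}$. By $o$-minimality,
$\varphi$ holds in $L_{a,\ep}$ exactly when it holds in $R_{a,r}$ for all sufficiently small
$r>0$ in $R$; i.e., when $a\in Y^*$. The same is true for $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\,(2) and (3)]
Cover the projection of $X$ by finitely many compact balls in $U$, and apply Theorem
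\ref{thm:local} over their union. We see that $\overline X$ is a $\cB$-set. We can thus assume
that $X$ is closed.

(2) Let $a\in X^*$, and let $b$ be a point such that $f(b)\geq0$ whenever $f\in\cB$ and
$f(a)\geq0$. We show that $b\in X^*$. Let $O$ be the convex hull of the ring
$\{f(a)/h(a):f,h\in\cB,\ h(b)\neq0\}$. If $f(b)\neq0$, then $f(a)$ is a unit of $O$ with the sign
of $f(b)$. Conversely, if $f(a)$ is a unit, then $h^2\leq f^2g^2$ at $a$, for some $g,h\in\cB$
with $h(b)\neq0$. This inequality holds at $b$, so $f(b)\neq0$. Therefore the point $\bar a$ of
Lemma \ref{lem:foot} satisfies $\bar a\equiv b$. By Remark \ref{rem:family}, the intersection of
$X^*$ with a closed ball of small real radius about $\bar a$ is $T$-definable over $M$. Its
distance from $\bar a$ belongs to $M$ and is at most $|a-\bar a|\in\fm$, so is zero. Hence
$\bar a\in X^*$, and $b\in X^*$.

By saturation, $a$ lies in the extension of a set $\{f_1\geq0,\dots,f_l\geq0\}\subset X$, where we
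include an inequality defining $\overline B$. By saturation again, finitely many such sets cover
$X$.

(3) Every $U$-bounded $\cB$-set $Z$ is a finite union of $\cB$-sets $W_i$ which are
$\cQ$-submanifolds. Indeed, given $a\in Z^*$, the manifold $W$ of Lemma \ref{lem:chart} (for
$\La=\IZ^m$) is a $\cB$-set, by (1). Its open subset on which the functions defining $Z$ have the
same signs as at $a$ lies in $Z$. Finitely many of these subsets cover $Z$.

We construct the strata by decreasing induction on $d$. Suppose that $Z\subset X$ is a closed
$\cB$-set of dimension at most $d$, and that $X\setminus Z$ has been stratified. Let $Z'$ be the set
of elements of $Z$ having a neighbourhood in which the following conditions hold:
\begin{itemize}
\item $Z$ coincides with some $W_i$ of dimension $d$;
\item $Z$ is contained in or disjoint from each given set, and the closure of each previous
stratum;
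\item each previous stratum satisfies Whitney's condition (b) along $Z$.
\end{itemize}
These are first-order conditions on germs, so $Z'$ is a $\cB$-set, by Theorem \ref{thm:local}. It
is open in $Z$. Condition (b) holds generically in an $o$-minimal structure \cite{Loi}, so
$\dim(Z\setminus Z')<d$. Take the components of $Z'$ as new strata, using (1), and continue with
$Z\setminus Z'$. The second condition gives compatibility and the frontier condition.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1) and (2), let $\cQ$ be the analytic class. In (1), let $t(x)$ list the variables and all
terms which occur as arguments of $\exp$ in a formula for $X$. Then $x\mapsto t(x)$ is a
homeomorphism of $X$ onto a $\cB$-set, where $n=0$. Apply Theorem \ref{thm:main}(1), and substitute
$t(x)$ for $t$. In (2), take the algebra $\cA$ generated by the coordinates and the chain.

In (3), let $\cA$ be generated by the coordinates and the derivatives of $G$ of all orders $\geq0$.
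Take an open box $V'\Subset V$ containing the given box, and a bounded open interval
$I\supset f(\overline{V'})$. Put $Z:=\{G=0\}\cap(V'\times I)$. The set $Z'\subset Z$ where $Z$ is
locally the graph of a continuous function on an open set is an $\cA$-set, by Theorem
\ref{thm:local}. The graph of $f$ meets $Z'$ in an open and closed subset, hence in an $\cA$-set.
Since $Z$ has empty interior, the projection of $Z\setminus Z'$ is nowhere dense, by cell
decomposition. This $\cA$-set is therefore dense in the graph over $V'$, and we take its closure.
\end{proof}

\begin{remark}
Stability under differentiation cannot be dropped. Let $G=(x_2-e^{x_1})^2$. A polynomial in
$x_1,x_2,G$ has the same sign on both sides of $\{G=0\}$ near a generic point of this curve.
Finitely many such polynomials therefore cannot separate the two components of $\{G>0\}$ in
$[-1,1]\times[0,3]$.
\end{remark}

\section{The number of inequalities}\label{sec:BS}

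In this section, $m=0$ and $X$ is as in Theorem \ref{thm:BS}. The following lemma takes the place
of the Artin--Lang theorem.

\begin{lemma}\label{lem:AL}
Let $\al$ be a ring homomorphism from $\cA$ to an ordered field, such that $\al(f)\geq0$ whenever
$f\geq0$ on $X$. Then $\al$ is \emph{realized} by a point $a\in X^*$; i.e., $f(a)$ and $\al(f)$ have
the same sign, for all $f\in\cA$.
\end{lemma}

\begin{proof}
For an ideal $P$, let $Z(P)$ denote its zero set in $X$. By (Q3), $Z(P)$ is the zero set of a single
nonnegative $p\in P$. Take $P=\ker\al$. If $f$ vanishes on $Z(P)$, then $f^{2L}\leq Cp$ on $X$, by
(Q2), so that $\al(f)=0$. Thus $\ker\al$ is the full ideal of its zero set, which is therefore
nonempty. By (Q3) and Noetherian induction, we can assume the lemma for all homomorphisms with
strictly larger kernel.

Let $K:=\Frac\al(\cA)\supset\IR$. If $K=\IR$, any element of $Z(\ker\al)$ realizes $\al$. Suppose that
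$K\neq\IR$. The elements of $\al(\cA)$ are finite, since $X$ is compact. For each proper convex
subring $O$ of $K$, the composite $\al_O:\cA\to O/\fm$ satisfies the hypothesis of the lemma, and has
kernel $P_O\supsetneq\ker\al$. So $\al_O$ is realized by a point. The $P_O$ form a chain, and (V2),
applied to this point, shows that at most $n+1$ of them contain a given one. There is therefore a
smallest, $P=P_O$. Let $\bar a$ realize $\al_O$.

The powers of any nonzero $\eta\in\al(P)$ tend to zero in $K$. Otherwise, the convex hull $O'$ of
$\IZ[1/\eta]$ would be proper, with $P\not\subset P_{O'}$. Fix such an $\eta>0$. The ring $O$ is bounded
by $1/\eta$. Let $\widehat K$ be the completion of $K$.

Take $(s,u)$ and $\Delta$ as in Lemma \ref{lem:chart}, for the ideal $P$ of $\bar a$. Then $\al$ extends
to $\cA[1/\Delta]\to O$. We use the classical construction of a retraction from commuting
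derivations. Consider the ring homomorphism
$$
\Phi:\cA\to\cA[1/\Delta][[w]],\qquad\Phi(f):=\sum_\beta\partial_u^\beta f\,\frac{w^\beta}{\beta!}.
$$
We have $f=\sum_\gamma\Phi(\partial^\gamma f)(x-\Phi(x))^\gamma/\gamma!$, since the right-hand side is
$f$ at $w=0$ and has zero $w$-derivatives, by the chain rule. Apply $\al$ to the coefficients and
substitute $w=-\al(u)$. We get a homomorphism $\sigma:\cA\to\widehat K$ such that
\begin{equation}\label{eq:sigma}
\al(f)=\sum_\gamma\sigma(\partial^\gamma f)\,\frac{v^\gamma}{\gamma!},\qquad v:=\al(x)-\sigma(x),
\end{equation}
where the powers of each $v_i$ tend to zero. Note that $\sigma(f)=\lim\al(F_j)$, with $F_j$ as in
\eqref{eq:Fj}. If $f\notin P$, then $\sigma(f)$ has the sign of $\al(f)$, which is that of $f(\bar a)$.

We claim that $\sigma(f)=0$ if $f\in P$. Put $Z:=Z(P)$. We first show that, for every $j$, there are
$k$ and $C$ such that $\Delta^kF_j\in\cA$ and
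\begin{equation}\label{eq:loj}
|\Delta^kF_j|\leq C\dist(\cdot,Z)^j\quad\text{on }X.
\end{equation}
Increasing $k$, we need consider only $x\in X$ with $\Delta(x)\neq0$. Lemma \ref{lem:ift} applies to
$(s,u)$ at $x$, with $\ep=c|\Delta(x)|$ for a small constant $c$. If $\dist(x,Z)\geq\ep^{2q+1}$, then
\eqref{eq:loj} holds for large $k$. Otherwise, let $z\in Z$ be nearest to $x$. Both $(s(z),0)$ and
$(s(x),0)$ lie in the ball of radius $\ep^{2q}$ on which $(s,u)$ has been inverted. By Lemma
\ref{lem:chart}(2), the restriction of $f$ to $\{u=0\}$ is flat at $z$. By quasianalyticity, $f$ vanishes
at the point with coordinates $(s(x),0)$. Since $|\Delta|\geq|\Delta(x)|/2$ on the ball of radius $\ep^q$
about $x$, Taylor's formula gives $|F_j(x)|\leq C|\Delta(x)|^{-k}|u(x)|^j$. As $|u(x)|\leq C|x-z|$, we get
\eqref{eq:loj}.

Choose a nonnegative $p\in P$ with zero set $Z$. By (Q2), there is $L$, independent of $j$, such that
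$(\Delta^kF_j)^{2L}\leq C_jp^j$ on $X$. Since $\al(\Delta)$ is a unit of $O$, it follows that
$\al(F_j)^{2L}\leq\al(p)^j/\eta$. This tends to zero, proving the claim.

Thus $\sigma(f)\mapsto f(\bar a)$ is an isomorphism of ordered rings. By saturation, it extends to an
embedding of the ordered field $\widehat K$ in $R$, which we regard as an inclusion. Put $a':=\bar a+v$.
By \eqref{eq:sigma} and Taylor's formula, $|f(a')-\al(f)|\leq\eta^j$ for all $j$ and all $f\in\cA$. Let $O''$
be the convex hull of $\IZ[1/\eta]$ in $R$. Then $f(a')$ and $\al(f)$ have the same residue, and the nonzero
elements of $K$ are units of $O''$. The representative $a$ of $a'$ given by Lemma \ref{lem:foot} therefore
realizes $\al$. In particular, all $h_i(a)\geq0$, so that $a\in X^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BS}]
Let $\cX$ be the subset of the real spectrum of $\cA$ defined by the preordering of functions nonnegative
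on $X$. It contains $X$. We use two general results, neither of which requires a Noetherian ring.
\begin{itemize}
\item (Stability formula; \cite[Cor.\,V.1.6]{ABR}, \cite[Ch.\,7]{Ma}.) Let $d\geq1$. Suppose that every
finite fan of a residue field of $\cA$ which is contained in $\cX$ has at most $2^d$ elements. Then every
basic open subset of $\cX$ is defined by $d$ strict inequalities.
\item (Br\"ocker's trivialization theorem; \cite[\S VI.1]{ABR}.) Given a fan of a field, there is a valuation
ring, convex for each of its orderings, on whose residue field the fan induces $e\leq2$ orderings.
\end{itemize}
Consider a finite fan contained in $\cX$, and let $\Gamma$ be the value group of such a valuation ring. By the
Baer--Krull theorem, the fan has at most $e\,|\Gamma/2\Gamma|\leq e\,2^r$ elements, where $r$ is the rational
rank of $\Gamma$.

By Lemma \ref{lem:AL}, an ordering of the fan is realized by some $a\in X^*$. The field is then
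$\Frac\cA(a)\subset\IR\langle a\rangle$, and $\IR\langle a\rangle$ has at most $d$ generators, since $\dim X=d$.
By (V2), the valuation given by the finite elements has a value group $\Gamma_0$ of rational rank at most $d$.
Now $\Gamma$ is a quotient of $\Gamma_0$, so $r\leq d$. If $e=2$, the residue field is not $\IR$; hence $\Gamma$ is
a proper quotient, and $r\leq d-1$. In either case, the fan has at most $2^d$ elements. The theorem follows by
applying the stability formula and restricting to $X$.
\end{proof}

\end{document}
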